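\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\hv}{\hat v}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title[Moments for the relativistic Vlasov--Maxwell system]
{Propagation of moments for weak solutions of the relativistic Vlasov--Maxwell system}
\author{Claude}
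\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the momentum moments of weak solutions to the three-dimensional
relativistic Vlasov--Maxwell system. Every moment of order $k>1$, that is, of any
order above the energy, is shown to stay finite for all time along the
DiPerna--Lions solutions, provided that the initial transverse field has some
Sobolev regularity. The distribution function is merely bounded, and no
smallness, symmetry or compact support is required. We also obtain Sobolev
regularity of the electromagnetic field from assumptions on the data alone.
\end{abstract}

\maketitle

\section{Introduction}

In a collisionless plasma the particles interact only through the field that they
generate together. Conservation of energy limits the total momentum that this
field can give them. It does not prevent a small fraction of the particles from
being accelerated very strongly. The size of that fraction is measured by the
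moments of the distribution function, and a basic question of kinetic theory is
whether a moment that is finite initially remains so.

For the Vlasov--Poisson system the question was answered by Lions--Perthame
\cite{LP} for moments of order $k>3$. Pallard \cite{Pal} reached every order above
the energy in the whole space, and Wang \cite{W1} did so on the torus. Very
recently Wang \cite{W2} obtained global propagation for $k>1$ in the repulsive
relativistic Vlasov--Poisson system. In these models the field is recovered from
the density by an elliptic equation.

Here we consider the relativistic Vlasov--Maxwell system
\begin{equation}\label{RVM}
\begin{split}
&\partial_tf+\hv\cdot\nabla_xf+\Dv_v(Ff)=0,\qquad F=E+\hv\times B,\\
&\partial_tE-\curl B=-j,\qquad \partial_tB+\curl E=0,\\
&\Dv E=\rho,\qquad \Dv B=0,
\end{split}
\end{equation}
with data $(f_0,E_0,B_0)$ at $t=0$. The position $x$ and the momentum $v$ range
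over $\R^3$, and
\[
\gamma=\sqrt{1+|v|^2},\qquad \hv=v/\gamma,\qquad \rho=\int f\,dv,\qquad j=\int\hv f\,dv .
\]
The kinetic energy $\iint\gamma f\,dx\,dv$ is the moment of order one. Global weak
solutions for bounded $f_0$ and finite energy were constructed by DiPerna--Lions
\cite{DL}; we use the relativistic version of the construction given by Rein
\cite{Rein}. Maxwell's equations gain no derivative in general, and fast particles
resonate with the waves. For this reason the electrostatic arguments do not carry
over.

The literature on moments for \eqref{RVM} concerns mostly classical solutions.
Following Glassey--Strauss \cite{GS}, it shows that such a solution can be
continued as long as a suitable moment is bounded; see Luk--Strain \cite{LS} and
Patel \cite{Patel}. In \cite{LS} high moments are also propagated in two and in
two and one-half dimensions. A recent preprint \cite{OAI} proves global existence
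of classical solutions in three dimensions, for smooth compactly supported $f_0$
and fields with bounded derivatives of all orders. That result is not used here,
and it does not cover rough data or slowly decaying tails.

For weak solutions, Bouchut--Golse--Pallard \cite{BGP} and Besse--Bechouche
\cite{BB} proved regularity of the field under an integrability assumption on the
solution itself. The best exponent, from \cite{BB}, is
$(E,B)\in H^s_{\rm loc}$ with $s=6/(13+\sqrt{142})\approx0.24$. It requires $H^1$
initial fields and $\int\gamma f\,dv\in L^\infty_tL^2_x$; see also \cite{BBN}. As
far as we know, this last assumption had not been verified for any general class
of rough data.

Our objective is to propagate all moments of order $k>1$ for weak solutions, and
to remove such assumptions. We do this by estimating, with a rate, the flux of
energy through the momentum shell $\gamma\sim P$. The three main points are as
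follows.

\subsubsection*{Roughness of $f$}
The starting idea has an analogue in the work of Chen--Yu \cite{CY} on inhomogeneous
Euler flows, which builds on \cite{CET}. They use the transport equation to
exchange time regularity for spatial regularity. They also compensate for a merely
bounded density by letting the derivative fall on a test function made from the
mollified velocity. We test the Vlasov equation with functions made from
frequency-localized pieces of the field. The transport derivative then falls on
the field, where Maxwell's equations turn it into a spatial multiplier. The
resulting normal form is a dual version of those in \cite{GS,KS,BGP}. Its error
terms are estimated by the energy flux through null planes, with a plane wave
decomposition as in Tataru \cite{Tat}.

\subsubsection*{Resonant particles}
The Coulomb-like part of the field moves with the particles and cannot be removed
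in this way. We control it by an interaction Morawetz inequality. Such
inequalities come from \cite{CKSTT}, and related kinetic estimates appear in
\cite{Per,Serre,W1}. The usual multiplier is not adequate here, because the waves
make the velocities oscillate. We subtract this oscillation from the multiplier.

\subsubsection*{The energy level}
If only the energy is known to be bounded, these estimates are critical. To gain a
power of $P$ we combine velocity averaging, the cancellation of electric and
magnetic forces between particles moving together, and a second normal form. After
this first gain the problem is subcritical, and the order of the moment can be
raised step by step.

\subsection{Main results}
A \emph{weak solution} on $J=[0,T]$ is a distributional solution of \eqref{RVM} with
\[
0\le f\in L^\infty(J\times\R^6),\qquad \gamma f\in L^\infty(J;L^1),\qquad
K:=(E,B)\in L^\infty(J;L^2).
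\]
We always take its weakly continuous representative in time. We say that it has
\emph{finite flux} if there is a constant $C$ such that
\begin{equation}\label{flux}
\int_J\int_{\R^3}|E+\omega\times B|^2\,q(t-\omega\cdot x)\,dx\,dt\le C\|q\|_{L^1(\R)}
\end{equation}
for all $\omega\in\mathbb S^2$ and all $q\ge0$. This is the standard bound on the
energy crossing a null plane. The solutions constructed in \cite{Rein} satisfy it
for every $T$, by Lemma \ref{lem_flux}. Let $\Pi$ be the projection onto
divergence-free fields.

\begin{Theorem}\label{thm1}
Let $1<k<5$ and $s_0>\frac{k-1}{k+3}$. Let $(f,E,B)$ be a weak solution on $[0,T]$
with finite flux. Assume
\[
\iint\gamma^kf_0\,dx\,dv<\infty,\qquad \Pi E_0,\ B_0\in H^{s_0}(\R^3).
\]
Then
\begin{equation}\label{moment}
\sup_{0\le t\le T}\iint\gamma^kf(t)\,dx\,dv<\infty .
\end{equation}
Moreover $E,B\in L^\infty(0,T;H^s)$ for all
$s<\min\big\{s_0,\frac12,\frac{3(k-1)}{2(k+3)}\big\}$.
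\end{Theorem}

\begin{Remark}
Consequently, any such data with $0\le f_0\in L^\infty$, $E_0\in L^2$,
$\Dv E_0=\int f_0\,dv$ and $\Dv B_0=0$ give rise to a global weak solution
satisfying \eqref{moment} for every $T$. The regularity required of the field
tends to zero as $k\to1$. We do not claim that it is optimal.
\end{Remark}

The second theorem covers the remaining orders.

\begin{Theorem}\label{thm2}
Let $k\ge5$, and let $(f,E,B)$ be a weak solution on $[0,T]$ with finite flux. Assume
\[
\iint\gamma^kf_0\,dx\,dv<\infty,\qquad \Pi E_0,\ B_0\in H^1(\R^3).
\]
Then \eqref{moment} holds, and $E,B\in L^\infty(0,T;H^s)$ for all $s<1$.
\end{Theorem}

\begin{Remark}
Since $f$ is bounded, \eqref{moment} with $k=5$ gives
$\int\gamma f\,dv\in L^\infty_tL^2_x$. Thus the assumption made in \cite{BGP,BB}
follows from conditions on the data, and the exponent $0.24$ improves to any $s<1$.
\end{Remark}

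\section{Wave spaces and the key lemmas}

\subsection{Notation}
The parameters $P,\la,\mu\ge1$ and $\theta\le2$ are dyadic. Implicit constants do
not depend on them or on $t\in J$. The number $\ve>0$ is arbitrarily small and may
change from line to line. Fix a smooth nonincreasing $\beta_0$, equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$, and put $\beta(r)=\beta_0(r)-\beta_0(2r)$. We
write $K_1=\beta_0(|D|)K$ and $K_\la=\beta(|D|/\la)K$ for $\la\ge2$, and similarly
for other functions. Set
\[
\chi_P=\beta(\gamma/P),\quad A_P=\{P/4\le\gamma\le4P\},\quad f^P=1_{A_P}f,\quad
\rho^P=\int f^Pdv,
\]
\[
m_P=\sup_{t\in J}\iint f^P\,dx\,dv,\qquad \av{h}=\int_J\iint f^P|h|\,dx\,dv\,dt .
\]
The set $A_P$ is covered by five of the cutoffs $\chi_{P'}$. Hence a power bound
proved for all $\chi_Pf$ also holds for all $f^P$. The norms $\|\cdot\|_2$ and
$\|\cdot\|_{2,\infty}$ are those of $L^2_{t,x,v}$ and $L^2_tL^\infty_{x,v}$ on
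$J\times\R^3\times A_P$. For functions of $(t,x)$ they are taken on $J\times\R^3$.

Throughout, $\sigma\in[0,2)$ is an exponent for which $m_P\ls P^{-1-2\sigma}$. By
the energy bound we may always take $\sigma=0$. As $f$ is bounded,
\begin{equation}\label{basic}
\|f^P(t)\|_{L^2}\ls P^{-1/2-\sigma},\qquad \|\rho^P(t)\|_{L^2}\ls P^{1-\sigma}.
\end{equation}

Let $L=\partial_t+\hv\cdot\nabla_x$ and $\cD=L+F\cdot\nabla_v$. For a bounded
Lipschitz $\phi(t,x,v)$ with bounded support in $v$, the Vlasov equation gives
\begin{equation}\label{weak}
\Big[\iint f\phi\,dx\,dv\Big]_0^t=\int_0^t\iint f\,\cD\phi\,dx\,dv\,dt'.
\end{equation}
No decay in $x$ is needed, because $\rho^P\in L^\infty_t(L^1\cap L^2)$. In particular
\begin{equation}\label{mass}
\iint\chi_Pf(t)=\iint\chi_Pf_0+\frac{\cW_P(t)}P,\qquad
\cW_P(t):=\int_0^t\iint\beta'(\gamma/P)\,f\,\hv\cdot E .
\end{equation}
Our task is to estimate $\cW_P$.

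\begin{Lemma}\label{lem_flux}
The weak solutions constructed in \cite{Rein} have finite flux.
\end{Lemma}
\begin{proof}
They are weak limits of smooth triples $(f_n,E_n,B_n)$ of the following kind. With
$d_n$ an even mollifier of width $1/n$, the field $(E_n,B_n)$ solves Maxwell's
evolution equations with current $d_n*j_n$, and $f_n$ solves the Vlasov equation
with field $d_n*(E_n,B_n)$. The energies and the norms $\|f_n\|_{L^\infty}$ are
uniformly bounded, hence so is $\|j_n(t)\|_{L^{4/3}}$. Put
$e_n=\int\gamma f_n\,dv+\frac12(|E_n|^2+|B_n|^2)$ and
$p_n=\int vf_n\,dv+E_n\times B_n$. Then
\[
\partial_te_n+\Dv p_n=j_n\cdot(d_n*E_n)-(d_n*j_n)\cdot E_n,\qquad
e_n-\omega\cdot p_n\ge\tfrac12|E_n+\omega\times B_n|^2 .
\]
Test with $Q(t-\omega\cdot x)$, where $Q'=q\in C_c^\infty$, $q\ge0$ and
$Q(-\infty)=0$. The right side produces the commutator $d_n*(Qj_n)-Q\,d_n*j_n$,
whose $L^2$ norm is $\ls n^{-1}\|q\|_{L^\infty}\|d_n*|j_n|\|_{L^2}\ls
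n^{-1/4}\|q\|_{L^\infty}$. The boundary terms are $\ls\|q\|_{L^1}$. Lower
semicontinuity gives \eqref{flux} for smooth $q$, and hence for all $q$.
\end{proof}

The next lemma is the averaging lemma of \cite{DL}, with the dependence on $P$
recorded.

\begin{Lemma}\label{lem_av}
$\|\rho^P\|_2\ls P^{13/14}$.
\end{Lemma}
\begin{proof}
We may assume that $P$ is large. Take $\psi\in C_c^\infty(0,T)$ with $0\le\psi\le1$
and $|\psi'|\ls P$, equal to $1$ outside a set of measure $\ls1/P$. By
\eqref{basic} that set contributes $O(P^{1/2})$. The function $h=\psi\chi_Pf$ solves
$Lh=h_0+\Dv_vh_1$, with
\[
\|h\|_2\ls P^{-1/2},\qquad\|h_0\|_2\ls P^{1/2},\qquad\|h_1\|_2\ls P^{3/2}.
\]
Take the Fourier transform in $(t,x)$. The set of $v\in A_P$ with
$|\tau+\hv\cdot\xi|\le a$ has measure $\ls P^3a/|\xi|$. Split $\int\widehat h\,dv$
with the cutoff $\beta_0(|\tau+\hv\cdot\xi|/a)$. On the complementary part use the
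equation and integrate by parts in $v$. For $\mu\ge P$ and $a=(P\mu)^{1/2}$, the
Cauchy--Schwarz inequality gives
\[
\Big\|\Big(\int h\,dv\Big)_\mu\Big\|_2\ls
P\Big(\frac a\mu\Big)^{1/2}+\frac{P^2}{(a\mu)^{1/2}}+\frac{P^2\mu^{1/2}}{a^{3/2}}
\ls P^{5/4}\mu^{-1/4}.
\]
Use this for $\mu\ge P^{9/7}$, and Bernstein's bound $\mu^{3/2}/P$ for smaller $\mu$.
\end{proof}

\subsection{Half waves}
Write $\nu=\xi/|\xi|$ and
\[
d=1+\hv\cdot\nu=\tfrac12\big(|\hv+\nu|^2+\gamma^{-2}\big).
\]
We identify symbols with the corresponding Fourier multipliers in $x$. Put
$E^\parallel=E-\Pi E=-i\nu|\xi|^{-1}\rho$ and $u=\frac12(\Pi E+\nu\times B)$. Then
$\Pi E=2\Re u$, $B=-2\Re(\nu\times u)$, and
\begin{equation}\label{half}
(\partial_t-i|D|)u=-\tfrac12\Pi j,\qquad F=E^\parallel+2\Re(Au),\qquad
Au:=d\,u-\nu\,(\hv\cdot u).
\end{equation}
For a vector $V$ let $V^0=\hv\cdot V$ and $V^\perp=V-V^0\hv$. Thus
$\cD\gamma=F^0$ and $\cD\hv=F^\perp/\gamma$. Moreover
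\begin{equation}\label{null}
(Au)^0=\Pi\hv\cdot u,\qquad (Au)^\perp=d\,u-(\nu+\hv)(\Pi\hv\cdot u),\qquad
\Pi\hv=\Pi(\hv+\nu).
\end{equation}

A \emph{wave of frequency} $\la$ is a function $w\in L^2(\R^4)$ with spatial
spectrum in $\la/2\le|\xi|\le2\la$. It can be written
$w=\int e^{i\zeta t}w_\zeta\,d\zeta$, with free waves
$w_\zeta(t)=e^{it|D|}w_\zeta(0)$. As in \cite{KM}, we set
\[
\|w\|_X^2=\int(1+|\zeta|)\,\|w_\zeta(0)\|_{L^2}^2\,d\zeta .
\]
Then $\int_{|\zeta|\le\la}\|w_\zeta(0)\|_{L^2}\,d\zeta\ls\la^\ve\|w\|_X$, and the
part of $w$ with $|\zeta|>a$ has $L^2$ norm $\ls a^{-1/2}\|w\|_X$.

For a free wave of frequency $\la$, Strichartz's inequality \cite{KT} states that
$\|w\|_{L^q_tL^r_x}\ls\la^{1-2/r}\|w(0)\|_{L^2}$ if $\frac1q+\frac1r=\frac12$ and
$r<\infty$. Taking $r$ large and using Bernstein's inequality, we get
\begin{equation}\label{str}
\|w\|_{2,\infty}\ls\la^{1+\ve}\|w(0)\|_{L^2}\ \text{ for free waves},\qquad
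\|w\|_{2,\infty}\ls\la^{1+\ve}\|w\|_X\ \text{ in general}.
\end{equation}
For the second bound, use the first when $|\zeta|\le\la$ and Bernstein's inequality
when $|\zeta|>\la$.

For $\la\ge2$, extend $u_\la$ as a free wave outside $J$ and multiply it by a fixed
$\psi\in C_c^\infty(\R)$ equal to $1$ on $J$. We still call the result $u_\la$; note
that $\|u_\la\|_{L^2(\R^4)}\ls1$. Define
\[
\cN_\la=\|u_\la\|_X+\|K_\la\|_{L^\infty(J;L^2)}+\la^{1/2}\|E^\parallel_\la\|_2,
\qquad \cN_1=1 .
\]
By \eqref{str} and Bernstein's inequality,
\begin{equation}\label{Kinf}
\|K_\la\|_{2,\infty}\ls\la^{1+\ve}\cN_\la .
\end{equation}

\begin{Lemma}\label{lem_bil}
Fix $v$, and let $w$ be a free wave of frequency $\la$ with spectrum in
$|\nu+\hv|\ls\theta$. Then
\[
\|\,|F(\cdot,\cdot,v)|\,w\|_{L^2(J\times\R^3)}\ls
\la^{1+\ve}\theta\,(\la\theta)^{-s}\|w(0)\|_{L^2}
\]
holds with $s=0$. It also holds with $0<s<\frac12$ if $\la\theta\gtrsim1$ and
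$\cN_\mu\ls\mu^{-s}$ for all $\mu$.
\end{Lemma}
\begin{proof}
We may take $w$ scalar. In polar coordinates $\xi=-r\eta$ we have
$w=\int w^\eta(t-\eta\cdot x)\,d\eta$, where $\eta$ ranges over the cap
$|\eta-\hv|\ls\theta$ of $\mathbb S^2$. By Plancherel and Cauchy--Schwarz,
$\int\|w^\eta\|_{L^2(\R)}\,d\eta\ls\la\theta\|w(0)\|_{L^2}$. Now
\[
Fw=\int(E+\eta\times B)\,w^\eta\,d\eta+\Big(\int(\hv-\eta)\,w^\eta\,d\eta\Big)\times B .
\]
The first term is bounded by \eqref{flux} with $q=|w^\eta|^2$. The bracket in the
second term is a free wave of norm $\ls\theta\|w(0)\|_{L^2}$, so we use \eqref{str}
and $B\in L^\infty_tL^2_x$. This proves the case $s=0$.

For $s>0$, write $K=\sum K_\mu$. The frequencies $\mu\le1+\la\theta$ contribute
$(\la\theta)^{1-s+\ve}\|w(0)\|_{L^2}$, by \eqref{Kinf}. For the others we repeat the
argument above. It suffices to know that $K_\mu$ satisfies \eqref{flux} with
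$C\ls\mu^\ve\cN_\mu^2$. A vacuum solution of Maxwell's equations satisfies
\eqref{flux} with $C$ bounded by a multiple of its energy, as in Lemma
\ref{lem_flux}. This handles the part $|\zeta|\le\mu$ of $u_\mu$. The rest of
$K_\mu$, which includes $E^\parallel_\mu$, is a function $h$ with
$\|h\|_2\ls\mu^{-1/2}\cN_\mu$. Bernstein's inequality in the direction $\omega$ gives
$\int_J\int|h|^2q(t-\omega\cdot x)\ls\mu\|h\|_2^2\|q\|_{L^1}$.
\end{proof}

\subsection{The normal form}
We decompose in angle using $\sum_{\theta\le2}\beta(\sqrt d/\theta)=1$. On $A_P$
only $\theta\gtrsim1/P$ occurs, so there are $O(\log2P)$ terms. We assume
$\theta\gtrsim1/P$ from now on.

Let $\cS=\cS(P,\la,\theta)$ be the class of symbols $a(\xi,v)$, $v\in A_P$, supported
in $\la/4\le|\xi|\le4\la$ and $d\ls\theta^2$, for which all the derivatives
$(\la\hv\cdot\nabla_\xi)^l(\la\theta\nabla_\xi)^\alpha a$ are bounded, uniformly in
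the parameters. Let $\cS'$ be the class of $a\in\cS$ for which
$P\theta\nabla_va$, $P\hv\cdot\nabla_va$ and $(P\theta)^2\nabla_v^2a$ also belong to
$\cS$. We have
\[
\nabla_\xi d=\Pi\hv/|\xi|,\qquad \nabla_vd=\gamma^{-1}(\nu+\hv-d\,\hv),\qquad
\hv\cdot\nabla_vd=\gamma^{-3}\,\hv\cdot\nu .
\]
From these formulas and $\theta\gtrsim1/P$ one checks that $d/\theta^2$ and
$(\nu+\hv)/\theta$ obey the derivative bounds of $\cS'$ on this support. So, by
\eqref{null}, after localization to $|\xi|\sim\la$ and $d\sim\theta^2$,
\begin{equation}\label{sizes}
\Pi\hv,\ A,\ A^0\in\theta\,\cS',\qquad A^\perp\in\theta^2\cS' .
\end{equation}

The support of $a\in\cS$ has measure $\ls\la^3\theta^2$ in $\xi$ and
$\ls P^3\theta^2$ in $v$. Integrating by parts, we bound its kernel by a multiple of
\[
\Phi_{\la,\theta}(z,v)=\la^3\theta^2\big(1+\la|\hv\cdot z|+\la\theta|z|\big)^{-10},
\qquad \int\Phi_{\la,\theta}\,dz\ls1 .
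\]
We write $\Phi_\la(z)=\la^3(1+\la|z|)^{-10}$, so that
$\Phi_{\la,1}\sim\Phi_\la\sim\Phi_\la*\Phi_\la$. Define
\[
\cI_P(\la,\theta)=\int_J\int f^P(t,x,v)f^P(t,x',v')\,\Phi_{\la,\theta}(x-x',v)
\,dx\,dv\,dx'\,dv'\,dt .
\]
Then
\begin{equation}\label{Itriv}
\|\Phi_\la*\rho^P\|_2^2\sim\cI_P(\la,1),\qquad
\cI_P(\la,\theta)\ls\min\{P^3m_P,\ \la^3m_P^2\}.
\end{equation}
For $a\in\cS$ and $h=h(t,x)$ we have
\begin{equation}\label{TT}
\av{a(D,v)h}\ls\cI_P(\la,\theta)^{1/2}\,\|h\|_2 .
\end{equation}
Indeed, the left side is at most $\|h\|_2\,\|\int a(D,v)^*(f^P\varsigma)\,dv\|_2$
for some function $\varsigma$ with $|\varsigma|\le1$. Expand the square of the last
norm. The product $a(\xi,v)a(\xi,v')^*$ vanishes unless $|\hv-\hv'|\ls\theta$, and
in that case its kernel is $O(\Phi_{\la,\theta}(\cdot,v))$.

Let $w$ be a wave of frequency $\la$, and put $N=\|w\|_X$. We denote by $\mathsf h$
any function of the form $\int_{|\zeta|\le\la}e^{i\zeta t}a_\zeta(D,v)w_\zeta\,d\zeta$,
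with $a_\zeta$ bounded in $\cS$. Then
\begin{equation}\label{hbounds}
\begin{gathered}
\|\mathsf h\|_2\ls P^{3/2}\theta\|w\|_{L^2},\qquad
\|\mathsf h\|_{2,\infty}\ls\la^{1+\ve}N,\\
\|\,|F|\,\mathsf h\|_2\ls\la^{1+\ve}P^{3/2}\theta^2(\la\theta)^{-s}N,\\
\|\mathsf h(t)\|_{L^\infty_{x,v}}\ls\la^{3/2+\ve}\theta N,\qquad
\|\mathsf h(t)\|_{L^2_{x,v}}\ls\la^\ve P^{3/2}\theta N,
\end{gathered}
\end{equation}
where $s$ is as in Lemma \ref{lem_bil}. The $L^2$ bounds follow from Plancherel's
theorem and the measure of the support in $v$. For the one containing $F$, apply
Lemma \ref{lem_bil} first, for each $v$ and $\zeta$. The bound in
$\|\cdot\|_{2,\infty}$ follows from \eqref{str} and the kernel estimate. The
pointwise bound follows from the measure of the support in $\xi$.

\begin{Lemma}\label{lem_nf}
Let $a\in\cS'$ be supported in $\theta^2/4\le d\le4\theta^2$. Then
$\theta\,a(D,v)w=Lg+r$, where each of
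\begin{equation}\label{table}
\la\theta g,\quad\theta^{-1}Lg,\quad\la P\theta^2\nabla_vg,\quad
\la P\theta\,\hv\cdot\nabla_vg,\quad PL\nabla_vg,\quad\la P^2\theta^3\nabla_v^2g
\end{equation}
is of the form $\mathsf h$. Moreover,
\begin{align}
\av r&\ls\big(\cI_P(\la,\theta)/\la\big)^{1/2}N,\label{res}\\
\av{|F|\big(|\nabla_vg|+|g|/P\big)}&\ls
\min\big\{\la^\ve P^{-\sigma}(\la\theta)^{-s}N,\ P^3\la^{-1}\|w\|_{L^2}\big\},\label{cubic}\\
\sup_t\iint f^P|g|&\ls\la^\ve N\min\big\{\la^{1/2}P^{-1-2\sigma},\ P^{1-\sigma}\la^{-1}\big\}.
\label{bdry}
\end{align}
\end{Lemma}
\begin{proof}
On $e^{i\zeta t}w_\zeta$ the operator $L$ acts as the multiplier $i(\zeta+|\xi|d)$.
On the support of $a$ we have $|\xi|d\ge\la\theta^2/16$. We therefore set
\[
g=\int_{|\zeta|\le\la\theta^2/32}e^{i\zeta t}\,
\frac{\theta\,a}{i(\zeta+|\xi|d)}\,w_\zeta\,d\zeta .
\]
The symbol is bounded in $(\la\theta)^{-1}\cS'$, which gives \eqref{table}. The
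remainder $r$ is $\theta a$ applied to a function of $L^2$ norm
$\ls(\la\theta^2)^{-1/2}N$, so \eqref{TT} gives \eqref{res}.

The left side of \eqref{cubic} is $\ls(\la P\theta^2)^{-1}\av{|F|\,\mathsf h}$. We
bound $\av{|F|\,\mathsf h}$ either by $\|f^P\|_2\|\,|F|\,\mathsf h\|_2$, or by
$\|K\|_2P^{3/2}\|\mathsf h\|_2$, and in the second case we use $\theta\gtrsim1/P$.
Finally, \eqref{bdry} follows from \eqref{basic} and the last line of
\eqref{hbounds}.
\end{proof}

The first application is an estimate of the field. Put
\[
\bar\sigma=\min\Big\{\frac12,\ \frac{3\sigma}{4+2\sigma}\Big\}.
\]

\begin{Lemma}\label{lem_field}
Let $s=0$, or let $0<s<\frac12$ and $\cN_\mu\ls\mu^{-s}$ for all $\mu$. Then for $\la\ge2$
\begin{multline*}
\cN_\la+\la^{-1/2}\|\Phi_\la*\rho\|_2\ls\|u_\la(0)\|_{L^2}+\la^{\ve-\bar\sigma}\\
+\la^\ve\sup_{P\le\la,\ \theta}\Big[\Big(\frac{\cI_P(\la,\theta)}\la\Big)^{1/2}
+\min\big\{P^{s-\sigma}\la^{-s},\ P^3\la^{-1}\big\}\Big].
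\end{multline*}
\end{Lemma}
\begin{proof}
An elementary computation gives
\begin{equation}\label{sumP}
\sum_P\min\{\la^{1/2}P^{-1-2\sigma},P^{1-\sigma}\la^{-1}\}\ls\la^{\ve-\bar\sigma};
\end{equation}
for $\sigma<1$ the sum is in fact of order $\la^{-(1+5\sigma)/(4+2\sigma)}$. This sum
controls $\|E^\parallel_\la\|_{L^\infty_tL^2_x}$, by Bernstein's inequality and
\eqref{basic}. Also
$\la^{1/2}\|E_\la^\parallel\|_2\ls\la^{-1/2}\|\Phi_\la*\rho\|_2$. To bound the
latter, sum the first relation in \eqref{Itriv} over $P\le\la$. For $P>\la$ use
$\|\Phi_\la*\rho^P\|_2\ls\la^{3/2}m_P$.

It remains to treat $u_\la$. Let $\Gamma$ be the supremum of
$|\int_0^t\int j\cdot\Pi w|$ in the Hermitian pairing, over $t\in J$ and waves $w$ of
frequency $\la$ with $\|w\|_X\le1$. Test \eqref{half} with $\psi$ times a free wave.
This gives $\|u_\la(t)\|_{L^2}\ls\|u_\la(0)\|_{L^2}+\Gamma$. The equation for the
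extension of $u_\la$ has source $-\frac12 1_J\Pi j_\la$, apart from the term with
$\psi'$. By duality, $\|u_\la\|_X$ obeys the same bound.

To estimate $\Gamma$, write $f=\sum\chi_Pf$. By \eqref{str}, the terms with $P>\la$
contribute $\sum\la^{1+\ve}m_P\ls\la^{\ve-2\sigma}$. For $P\le\la$, decompose
$\Pi\hv\cdot w$ in $\theta$ and apply Lemma \ref{lem_nf}; here
$\la\theta\gtrsim\la/P\ge1$. Integrate the term $Lg$ by parts, using \eqref{weak}
with $\phi=\chi_Pg$. The result follows from \eqref{res}--\eqref{sumP}, since there
are $O(\log^2\la)$ pairs $(P,\theta)$.
\end{proof}

\subsection{An interaction inequality}
A \emph{splitting} on $A_P$ is an identity $F=LG+R$ on $J\times\R^3\times A_P$, in
which $G$ is real, bounded and Lipschitz. We associate with it
\[
\mathcal C^\bullet=\av{R^\bullet}+\av{|F|\big(|\nabla_vG^\bullet|+|G^\bullet|/P\big)}
\quad(\bullet=0,\perp),\qquad \mathcal B=\sup_t\iint f^P|G|,
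\]
\[
D_P(\ell)=m_P+\frac{\mathcal C^0+\mathcal C^\perp}P+\frac{\av{|G^\perp|^2}}{\ell P^2},
\qquad \ell>0 .
\]
Since $\hv\cdot E=LG^0+R^0$, identity \eqref{weak} with $\phi=\beta'(\gamma/P)G^0$ gives
\begin{equation}\label{Wsplit}
|\cW_P(t)|\ls\mathcal C^0+\mathcal B .
\end{equation}

\begin{Lemma}\label{lem_mor}
Given splittings on $A_P$ and $A_{P'}$, we have for all $\ell>0$
\[
\frac1\ell\int_J\int_{|x-x'|\le\ell}(\chi_Pf)(t,x,v)\,(\chi_{P'}f)(t,x',v')\,|\hv-\hv'|^2
\ls m_{P'}D_P(\ell)+m_PD_{P'}(\ell).
\]
\end{Lemma}
\begin{proof}
Let $\tilde\chi(\gamma)$ be a smooth cutoff at scale $P$, equal to $1$ on $[P/2,2P]$
and supported in $(P/4,4P)$. Fix a smooth bounded map $\Theta:\R^3\to\R^3$ with
bounded gradient, such that $\Theta(z)=z$ for $|z|\le2$. Define a corrected weight
and a corrected velocity by
\[
\varpi=1-\beta_0\big(2|\tilde\chi-\tilde\chi'G^0|\big),\qquad
U=\Theta\big(\hv-G^\perp/\gamma\big).
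\]
Then $0\le\varpi\le1$, $\varpi$ is supported in $A_P$, and $\varpi=1$ on the support
of $\chi_P$. Also $|U-\hv|\ls|G^\perp|/P$. We compute
\begin{align*}
\cD(\tilde\chi-\tilde\chi'G^0)&=\tilde\chi'R^0-F\cdot\nabla_v(\tilde\chi'G^0),\\
\cD(\hv-G^\perp/\gamma)&=R^\perp/\gamma-F\cdot\nabla_v(G^\perp/\gamma).
\end{align*}
By the chain rule, $\av{\cD\varpi}+\av{\cD U}\ls(\mathcal C^0+\mathcal C^\perp)/P$.

Define $\varpi'$ and $U'$ in the same way for $P'$, evaluated at $(x',v')$. With
$a(z)=(\ell^2+|z|^2)^{1/2}$ and $f'=f(t,x',v')$, set
\[
I(t)=\int f\varpi\,f'\varpi'\;\nabla a(x-x')\cdot(U-U')\,dx\,dv\,dx'\,dv' .
\]
Then $|I|\ls m_Pm_{P'}$. By \eqref{weak}, the densities $\int f\varpi\,dv$ and
$\int f\varpi U\,dv$ satisfy balance laws with fluxes and sources in $L^1_{t,x}$.
Since $\nabla a$ is smooth with bounded derivatives, we may differentiate $I$. With
$V=\hv-\hv'$ we obtain
\[
\int_J\int f\varpi f'\varpi'\,\nabla^2a\,(V,U-U')\ls
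m_{P'}\Big(m_P+\frac{\mathcal C^0+\mathcal C^\perp}P\Big)+\text{the symmetric term}.
\]
Now $0\le\nabla^2a\le1/\ell$ everywhere, and $\nabla^2a\gtrsim1/\ell$ for
$|z|\le\ell$. Hence
\[
\nabla^2a\,(V,U-U')\ge\tfrac12\nabla^2a\,(V,V)
-\ell^{-1}\big(|U-\hv|^2+|U'-\hv'|^2\big),
\]
and the lemma follows.
\end{proof}

Suppose that $m_P$ and $D_P(\ell)$ are replaced by upper bounds valid for all $P$,
which are sums of powers of $P$ and of $1/\ell$. Then
\begin{equation}\label{Imor}
\cI_P(\la,\theta)\ls\la\theta^{1/2}\Big(P^3m_P^2\,D_P\big(1/(\la\theta)\big)\Big)^{1/2}.
\end{equation}
Indeed, for $\vartheta>0$ the set of $v'\in A_P$ with $|\hv-\hv'|\le\vartheta$ has
measure $\ls P^3\vartheta^2$. Such pairs contribute $\ls m_PP^3\vartheta^2$. For the
other pairs, bound $\Phi_{\la,\theta}$ by $\la^3\theta^2(1+\la\theta|z|)^{-10}$ and
apply Lemma \ref{lem_mor} with $\ell=2^n/(\la\theta)$, $n\ge0$. They contribute
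$\ls\vartheta^{-2}\la^2\theta\,m_PD_P(1/(\la\theta))$. Optimizing in $\vartheta$
gives \eqref{Imor}.

\section{Proof of Theorem \ref{thm1}}

For each $P$ fix a dyadic $\Lambda$ so large that
$\av{K-\sum_{\la\le\Lambda}K_\la}\le P^{-10}$. This is possible because $\rho^P$ and
$K$ are square integrable. In every splitting below, this tail and $K_1$ are put
into $R$; note that $\av{K_1}\ls m_P$. Sums in $\la$ run over
$2\le\la\le\Lambda$, and no estimate depends on $\Lambda$.

By \eqref{sizes} and Lemma \ref{lem_nf},
\begin{equation}\label{pieces}
\beta(\sqrt d/\theta)\,Au_\la=Lg_{\la,\theta}+r_{\la,\theta}.
\end{equation}
The estimates of that lemma hold for these functions and for their components
$g^0_{\la,\theta}$, $r^0_{\la,\theta}$, with $N\le\cN_\la$ and $\|w\|_{L^2}\ls1$. For
$g^\perp_{\la,\theta}$ and $r^\perp_{\la,\theta}$ they hold with an extra factor
$\theta$. In particular
\begin{equation}\label{gperp}
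\|g^\perp_{\la,\theta}\|_{2,\infty}\ls\la^\ve\cN_\la,\qquad
\|g^\perp_{\la,\theta}\|_2\ls P^{3/2}/\la .
\end{equation}
By \eqref{TT} we also have
\begin{equation}\label{coul}
\av{E^\parallel_\la}\ls\big(\cI_P(\la,1)/\la\big)^{1/2}\cN_\la .
\end{equation}
In the first two subsections we use only the energy and the flux, so that
$\sigma=s=0$.

\subsection{Bounds with an arbitrarily small loss}

\begin{Proposition}\label{prop1}
We have
\[
\cN_\la\ls\la^\ve,\qquad\|\Phi_\la*\rho\|_2\ls\la^{1/2+\ve},\qquad
\cI_P(\la,\theta)\ls\la\theta^{1/2}P^\ve .
\]
Moreover, there are splittings with $D_P(\ell)\ls P^{-1+\ve}(1+\ell^{-1}P^{-2})$.
\end{Proposition}
\begin{proof}
Suppose that $\cI_P(\la,\theta)\ls\la P^{2b}$ for all $P,\la,\theta$, where
$0<b\le\frac13$. By \eqref{Itriv} this holds for $b=\frac13$. Lemma \ref{lem_field}
then gives $\cN_\la+\la^{-1/2}\|\Phi_\la*\rho\|_2\ls\la^{b+\ve}$.

Take $G=2\Re\sum_{\la,\theta}g_{\la,\theta}$. Then $R$ consists of the
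$r_{\la,\theta}$, the $E^\parallel_\la$, and the two terms already mentioned. By
\eqref{res}, \eqref{cubic}, \eqref{coul} and $\cI_P\ls P^2$,
\[
\mathcal C^0+\mathcal C^\perp\ls P^\ve\sum_\la
\Big(\min\{P^b,P\la^{-1/2}\}\,\la^{b+\ve}+\min\{\la^{b+\ve},P^3\la^{-1}\}\Big)
\ls P^{3b+\ve}.
\]
Use the first bound in \eqref{gperp} for $\la\le P^2$ and the second for $\la>P^2$.
This gives $\av{|G^\perp|^2}\ls P^{-1+4b+\ve}$. Therefore
\[
D_P(\ell)\ls P^{-1+\ve}\big(P^{3b}+\ell^{-1}P^{4b-2}\big).
\]
From \eqref{Imor} and \eqref{Itriv} we infer
\[
\frac{\cI_P(\la,\theta)}\la\ls P^\ve\Big(\theta^{1/2}P^{3b/2}
+\min\Big\{\frac{P^2}\la,\ \theta P^{2b}\Big(\frac\la{P^2}\Big)^{1/2}\Big\}\Big).
\]
The minimum is at most $\theta^{2/3}P^{4b/3}$, by the geometric mean with weights
$\frac13$ and $\frac23$. So $\cI_P(\la,\theta)\ls\la\theta^{1/2}P^{3b/2+\ve}$, and $b$
can be replaced by $\frac45b$. After finitely many steps $b$ is as small as we wish.
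\end{proof}

\subsection{A power gain}

\begin{Proposition}\label{prop2}
There is $\delta>0$ such that $\sup_t|\cW_P(t)|\ls P^{-\delta}$.
\end{Proposition}
\begin{proof}
We may assume that $P$ is large. Let $\varphi\sim P^{-\delta_0}$ be dyadic, where
$\delta_0>0$ will be fixed in Step 1.

\smallskip
\emph{Step 1: a second splitting.} Put $d_\pm=1\pm\hv\cdot\nu$ and
$\kappa_\pm=\beta_0(\sqrt{d_\pm}/\varphi)$. These two cutoffs have disjoint supports.
For $\theta\le\varphi$ we keep \eqref{pieces}; these pieces add up to
$\kappa_+Au_\la$. For the rest we use the equation $Lu=i|\xi|d\,u-\frac12\Pi j$,
which holds on $J$ by \eqref{half}. It gives
\[
(1-\kappa_+)Au_\la=L\tilde g_\la+(1-\kappa_+)\,c_+j_\la,\qquad
\tilde g_\la=\frac{1-\kappa_+}{i|\xi|d}\,Au_\la,
\]
where
\[
c_\pm j=\pm\frac1{2i|\xi|}\Big(\Pi j\mp\frac{\nu\,(\hv\cdot\Pi j)}{d_\pm}\Big).
\]
Complex conjugation exchanges the operators $(\kappa_+,c_+)$ and $(\kappa_-,c_-)$.
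Using $d_++d_-=2$ and $d_+d_-=\gamma^{-2}+\hv\cdot\Pi\hv$, we find
\[
E^\parallel_\la+2\Re\big[(1-\kappa_+)c_+j_\la\big]=R'_\la+R''_\la,
\]
with
\begin{align*}
R'_\la&=2\Re\big[\kappa_+(E^\parallel_\la+c_-j_\la)\big],\\
R''_\la&=\frac{i\nu\,(1-\kappa_+-\kappa_-)}{|\xi|\,d_+d_-}
\Big(\hv\cdot\Pi(j_\la-\hv\rho_\la)-\gamma^{-2}\rho_\la\Big).
\end{align*}
The structure of $R''_\la$ expresses the cancellation between particles moving
together, because $j-\hv\rho=\int(\hv'-\hv)f'\,dv'$. We now use the splitting with
\[
G=2\Re\sum_\la\Big(\tilde g_\la+\sum_{\theta\le\varphi}g_{\la,\theta}\Big).
\]

On the supports of the symbols of $\tilde g_\la$ and $R''_\la$, the factors $d_\pm$
in the denominators are $\gtrsim\varphi^2$. Thus, for an absolute constant $C_0\ge1$,
\begin{align}
|\tilde g_\la|+P|\nabla_v\tilde g_\la|&\ls\varphi^{-C_0}\la^{-1}\,\Phi_\la*|u_\la|,
\label{gtilde}\\
|R''_\la|&\ls\varphi^{-C_0}\la^{-1}\iint\Phi_\la(x-x')
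\big(|\hv-\hv'|+P^{-2}\big)f'\,dx'\,dv' .\label{Roff}
\end{align}
We fix $\delta_0=1/(300C_0)$, so that $\varphi^{-C_0}\sim P^{1/300}$.

\smallskip
\emph{Step 2: the terms $R''_\la$.} We claim that
\begin{equation}\label{Roffsum}
\sum_\la\av{R''_\la}\ls\varphi^{-C_0}P^{-1/112+\ve}.
\end{equation}
By Proposition \ref{prop1}, $\la^{-1}\av{\Phi_\la*\rho}\ls P\la^{-1/2+\ve}$. This
disposes of the term $P^{-2}$ in \eqref{Roff}, and of all $\la\ge P^4$. It remains
to bound, for $\la\le P^4$, the sum over $P'$ of
\[
Y=\la^{-1}\int_J\int f^P(t,x,v)\,f^{P'}(t,x',v')\,\Phi_\la(x-x')\,|\hv-\hv'| .
\]
Since $Y\ls\la^2/(PP')$, the terms with $P'\ge P^8$ add up to $O(1/P)$. There remain
$O(\log^2P)$ pairs $(\la,P')$. Put
\[
\alpha=PP'/\la,\qquad\alpha'=\min\{P,P'\}^2/\la .
\]
We have three bounds for $Y$. First, by Lemma \ref{lem_av} and \eqref{basic},
$Y\ls P^{-1/14}\alpha$. Second, apply \eqref{basic} to the smaller of $P,P'$, and
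\eqref{Itriv} with Proposition \ref{prop1} to the larger. This gives
$Y\ls P^\ve\alpha'^{1/2}$. Third, use
$|\hv-\hv'|\le\vartheta+|\hv-\hv'|^2/\vartheta$. Estimate the first part by
\eqref{Itriv} and Proposition \ref{prop1}, and the second by Lemma \ref{lem_mor}
with the splittings of that proposition. After optimizing in $\vartheta$,
\[
Y\ls P^\ve\Big(\frac{1+1/\alpha'}\alpha\Big)^{1/2}.
\]
Use the first bound if $\alpha\le P^{1/28}$, the second if $\alpha'\le P^{-1/56}$,
and the third otherwise. In each case $Y\ls P^{-1/112+\ve}$, which proves
\eqref{Roffsum}.

\smallskip
\emph{Step 3: the other small terms.} On the support of $\kappa_+$ we have
$d_-\ge1$. So $R'_\la$ is the real part of a symbol in $\la^{-1}\cS(P,\la,\varphi)$
applied to $(\rho_\la,j_\la)$. By \eqref{TT}, \eqref{res} and Proposition
\ref{prop1}, for $\theta\le\varphi$,
\[
\av{R'_\la}+\av{r_{\la,\theta}}\ls\la^\ve\min\{\varphi^{1/4}P^\ve,\ P\la^{-1/2}\}.
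\]
These terms add up to $O(\varphi^{1/4}P^\ve)$. By \eqref{cubic} and the extra factor
$\theta$, the $g^\perp_{\la,\theta}$ contribute $O(\varphi P^\ve)$ to
$\mathcal C^\perp$.

For any $h$ we have
\begin{equation}\label{useav}
\av{|F|\,h}\ls\|K\|_{L^\infty_tL^2_x}\|\rho^P\|_2\|h\|_{2,\infty}
\ls P^{13/14}\|h\|_{2,\infty}.
\end{equation}
Together with \eqref{gtilde} and \eqref{str}, and with the plain $L^2$ bound for
large $\la$, this yields
\[
\av{|F|\big(|\nabla_v\tilde g_\la|+|\tilde g_\la|/P\big)}\ls
\varphi^{-C_0}\min\{P^{-1/14}\la^\ve,\ P^2\la^{-1}\}.
\]
By \eqref{gtilde}, the function $\varphi^{C_0}\tilde g_\la$ also obeys \eqref{bdry}
and \eqref{gperp}. In particular $\mathcal B\ls\varphi^{-C_0}P^{-1/3+\ve}$.

Put $\delta_1=\delta_0/5$. Collecting these bounds, we have
\begin{equation}\label{Ygain}
\mathcal C^\perp+\mathcal B\ls P^{-\delta_1},
\end{equation}
and the computation that led to \eqref{Wsplit} gives
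\[
\cW_P(t)=-\sum_\la\sum_{\theta\le\varphi}\int_0^t\iint f\,F\cdot Z_{\la,\theta}
+O(P^{-\delta_1}),
\]
where $Z_{\la,\theta}=2\Re\nabla_v\big(\beta'(\gamma/P)\,g^0_{\la,\theta}\big)$.

\smallskip
\emph{Step 4: the remaining term.} By \eqref{cubic}, the frequencies $\la\ge P^4$
contribute $O(P^{-1+\ve})$. It now suffices to gain a fixed power of $P$ for each
pair with $\la\le P^4$. Write $Z=Z_{\la,\theta}$. From \eqref{table} and
\eqref{hbounds},
\begin{equation}\label{Z}
\begin{gathered}
\|Z\|_{2,\infty}\ls\frac{P^\ve}{P\theta^2},\qquad
\|\,|F|\,Z\|_2\ls P^{1/2+\ve},\qquad
\|\,|F|\,\hv\cdot Z\|_2\ls\theta P^{1/2+\ve},\\
\|LZ\|_2\ls\theta P^{1/2},\qquad
\|\,|F|\,\nabla_vZ\|_2\ls\theta^{-1}P^{-1/2+\ve}.
\end{gathered}
\end{equation}
Let $\delta_2=\delta_1/4$. If $\theta\ge P^{-1/40}$, then \eqref{useav} gives the
bound $P^{-1/14+1/20+\ve}$. If $\theta\le P^{-1/2-\delta_2}$, we undo the
integration by parts. By \eqref{weak}, the integral is bounded by the boundary term
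\eqref{bdry} plus
$\av{Lg^0_{\la,\theta}}\ls P\theta^2\le P^{-2\delta_2}$.

Assume finally that $P^{-1/2-\delta_2}\le\theta\le P^{-1/40}$. Let $H=P^{3\delta_2}$
and $Z_H=H\Theta(Z/H)$, with $\Theta$ as in Lemma \ref{lem_mor}. Write
\[
F\cdot Z=F^0\,\hv\cdot Z+F^\perp\cdot(Z-Z_H)+F^\perp\cdot Z_H .
\]
By \eqref{basic} and \eqref{Z}, the first term contributes $O(\theta P^\ve)$.

The second term is $O(|F||Z|)$, and it vanishes outside the set $J'$ of times at
which $\|Z(t)\|_{L^\infty}>H$. By Chebyshev's inequality,
$|J'|^{1/2}\ls P^{2\delta_2+\ve}/H$. So this term contributes at most
\[
|J'|^{1/2}\,\|f^P\|_{L^\infty_tL^2_{x,v}}\,\|\,|F|\,Z\|_2\ls P^{-\delta_2+\ve}.
\]

In the third term substitute $F^\perp=LG^\perp+R^\perp$, and apply \eqref{weak} with
$\phi=G^\perp\cdot Z_H$. We have $|Z_H|\ls H$, $|LZ_H|\ls|LZ|$ and
$|\nabla_vZ_H|\ls|\nabla_vZ|$. Hence the contribution is
\[
\ls H(\mathcal C^\perp+\mathcal B)+\av{|G^\perp|\big(|LZ|+|F||\nabla_vZ|\big)} .
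\]
The first part is $O(P^{-\delta_2})$ by \eqref{Ygain}. For the second, split
$G^\perp=G_1+G_2$ at frequency $P^4$. By \eqref{gperp} and its analogue for
$\tilde g_\la$,
\[
\|G_1\|_{2,\infty}\ls\varphi^{-C_0}P^\ve,\qquad\|G_2\|_2\ls\varphi^{-C_0}P^{-5/2+\ve}.
\]
With \eqref{basic} and \eqref{Z}, the second part is therefore
\[
\ls\varphi^{-C_0}P^\ve\Big(\theta+\frac1{P\theta}+P^{-2}\Big)\ls P^{1/300-1/40+\ve}.
\]
This proves the proposition, with $\delta=\delta_2/2$.
\end{proof}

\subsection{Raising the order of the moment}
We now use the assumptions on the data. Let $\sigma_*=(k-1)/2<2$. For
$0<\sigma\le\sigma_*$, consider the statement
\begin{equation}\label{Asigma}
m_P\ls P^{-1-2\sigma}\quad\text{and}\quad\cI_P(\la,\theta)\ls\la P^{-3\sigma}
\qquad\text{for all }P,\la,\theta .
\end{equation}

It holds for some $\sigma>0$. Indeed, \eqref{mass} and Proposition \ref{prop2} give
$m_P\ls P^{-1-2\sigma_1}$, with $\sigma_1=\min\{\delta/2,\sigma_*\}$. If
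$\la\theta\le P^2$, then \eqref{Imor} and Proposition \ref{prop1} give
$\cI_P\ls\la P^{-2\sigma_1+\ve}$. If $\la\theta>P^2$, the same bound follows from
\eqref{Itriv}. So \eqref{Asigma} holds with $\sigma=\sigma_1/2$.

Assume \eqref{Asigma}. We first show that
\begin{equation}\label{Ns}
\cN_\la\ls\la^{-s}\qquad\text{for every }s<\min\{s_0,\bar\sigma\}.
\end{equation}
By \eqref{Asigma} and \eqref{Itriv},
$\cI_P/\la\ls\min\{P^{-3\sigma},P^{2-2\sigma}/\la\}\ls\la^{-2\bar\sigma}$. For
$0\le s\le\bar\sigma$ we have $s\le\min\{\frac12,\frac34\sigma\}$, and therefore
\[
\min\{P^{s-\sigma}\la^{-s},P^3\la^{-1}\}\le
\la^{-s-(\sigma-s)(1-s)/(3+\sigma-s)}\le\la^{-s-\sigma/40}.
\]
Starting from $s=0$, finitely many applications of Lemma \ref{lem_field} give
\eqref{Ns}.

The function $\min\{s_0,\bar\sigma\}-\sigma/(2+\sigma)$ is continuous and positive on
$[\sigma_1/2,\sigma_*]$. Here we use $\sigma_*<2$ and
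$s_0>\frac{k-1}{k+3}=\frac{\sigma_*}{2+\sigma_*}$. So we can choose $s$ in \eqref{Ns}
such that
\[
\eta:=s\Big(1+\frac\sigma2\Big)-\frac\sigma2\in(0,1)
\]
is bounded below, uniformly for $\sigma$ in this interval. Put
$\la_0=P^{1+\sigma/2}$. Then
\[
\la_0^{1-s}=P^{1-\eta},\qquad\la_0^{-s}=P^{-\sigma/2-\eta}.
\]

We use the splitting with $G=2\Re\sum_{\la\theta>\la_0}g_{\la,\theta}$. The pieces of
$Au_\la$ with $\la\theta\le\la_0$ are put entirely into $R$. By \eqref{sizes} and
\eqref{str}, each of them has $\|\cdot\|_{2,\infty}$ norm
$\ls\theta\la^{1-s+\ve}$. Similarly $\|E^\parallel_\la\|_{2,\infty}\ls\la^{1-s}$,
which we use for $\la\le\la_0$. Together with $K_1$ and the tail, these terms
contribute
\[
\ls m_P\,\la_0^{1-s+\ve}\ls P^{-2\sigma-\eta+\ve}
\]
to $\av R$. All the remaining terms have $\la\gtrsim\la_0$. Summing over them, we
obtain the following bounds:
\begin{align*}
\text{from \eqref{res} and \eqref{coul}:}&\qquad
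P^{-3\sigma/2}\la_0^{-s+\ve}\ls P^{-2\sigma-\eta+\ve},\\
\text{from \eqref{cubic}:}&\qquad
P^{-\sigma}\la_0^{-2s+\ve}\ls P^{-2\sigma-2\eta+\ve},\\
\text{from \eqref{bdry}:}&\qquad
P^{1-\sigma}\la_0^{-1-s+\ve}\ls P^{-2\sigma-\eta+\ve}.
\end{align*}
In view of \eqref{Wsplit} and \eqref{gperp}, it follows that
\begin{equation}\label{step}
\mathcal C^0+\mathcal C^\perp+\sup_t|\cW_P(t)|\ls P^{-2\sigma-\eta+\ve},\qquad
\|G^\perp\|_{2,\infty}\ls P^{-\sigma/2-\eta+\ve}.
\end{equation}

Let $\sigma'=\min\{\sigma+\eta/3,\sigma_*\}$. From \eqref{mass} and \eqref{step} we
get $m_P\ls P^{-1-2\sigma'}$, and then
\[
D_P(\ell)\ls P^{-1-2\sigma'}\big(1+\ell^{-1}P^{-2-\sigma'}\big).
\]
Thus $\cI_P\ls\la P^{-3\sigma'}$, by \eqref{Imor} if $\la\theta\le P^{2+\sigma'}$ and
by \eqref{Itriv} otherwise. So \eqref{Asigma} holds with $\sigma'$ in place of
$\sigma$.

After finitely many steps we reach $\sigma=\sigma_*$. Then \eqref{mass} and
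\eqref{step} yield
\[
\iint\gamma^kf(t)\ls\sum_PP^k\iint\chi_Pf_0+\sum_PP^{k-1}P^{-2\sigma_*-\eta+\ve}\ls1,
\]
which is \eqref{moment}. The regularity of the field follows from \eqref{Ns} with
$\sigma=\sigma_*$. This completes the proof of Theorem \ref{thm1}.\qed

\section{Proof of Theorem \ref{thm2}}

The results of the previous section apply to every order below $5$. They give
$m_P\ls P^{-5+\ve}$ and $\cN_\la\ls\la^{-1/2+\ve}$. Interpolating \eqref{Kinf} with
the $L^2$ bound, we find
\begin{equation}\label{q4}
K\in L^2(J;L^q)\qquad\text{for }2\le q<4 .
\end{equation}
We shall improve the exponent $q$ and then use the following observation.

\begin{Lemma}\label{lem_Lp}
If $K\in L^2(J;L^p)$ and $1\le k'\le k$ with $k'<p-3$, then \eqref{moment} holds
with $k'$ in place of $k$.
\end{Lemma}
\begin{proof}
Suppose $m_P\ls P^{-a}$ with $a\le k'$. Since
$\|\rho^P(t)\|_{L^{p'}}\ls P^{3/p}m_P^{1-1/p}$, we have
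$P^{-1}|\cW_P|\ls P^{-a-(p-3-a)/p}$. By \eqref{mass}, finitely many steps lead from
$a=1$ to $a=k'$. One more step makes the series $\sum P^{k'-1}\sup_t|\cW_P|$ converge.
\end{proof}

For $\la\ge2$, consider the symbols
\[
a_{P,\theta}=\chi_P\,\beta(|\xi|/\la)\,\beta(\sqrt d/\theta)\,\Pi\hv\in\theta\,\cS',
\qquad b_{P,\theta}=\frac{a_{P,\theta}}{2i|\xi|d}\in(\la\theta)^{-1}\cS',
\]
and put
\[
j_{P,\theta}=\int a_{P,\theta}f\,dv,\qquad y_{P,\theta}=\int b_{P,\theta}f\,dv,\qquad
S_{P,\theta}=\int\nabla_vb_{P,\theta}\cdot(Ff)\,dv .
\]
Then $\Pi j_\la=\sum_{P,\theta}j_{P,\theta}$, and the Vlasov equation gives
\[
(\partial_t-i|D|)\,y_{P,\theta}=-\tfrac12j_{P,\theta}+S_{P,\theta}.
\]
This is the Glassey--Strauss decomposition in Fourier variables, as in \cite{KS}.

Assume that $K\in L^2(J;L^q)$. By H\"older's inequality,
\[
\|Ff^P(t)\|_{L^2_{x,v}}\ls\|K(t)\|_{L^q}\,P^{3/q}m_P^{1/2-1/q}.
\]
Apply Cauchy--Schwarz in $v$, over a set of measure $\ls P^3\theta^2$, and
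Plancherel's theorem. We get
\[
\|j_{P,\theta}\|_{L^1_tL^2_x}\ls\theta^2P^{-1+\ve},\qquad
\|S_{P,\theta}\|_{L^1_tL^2_x}\ls(\la\theta)^{-1}P^{8/q-2+\ve}.
\]
In the same way $\|y_{P,\theta}(t)\|_{L^2}\ls\la^{-1}P^{3/2}m_P^{1/2}$. The kernel
bound and $\theta\gtrsim1/P$ give $\|y_{P,\theta}(t)\|_{L^\infty}\ls\la^{-1}P^4$. By
interpolation,
\begin{equation}\label{y}
\|y_{P,\theta}(t)\|_{L^r}\ls\la^{-1}P^{4-5/r}m_P^{1/r},\qquad2\le r\le\infty .
\end{equation}
The part of $E^\parallel_\la$ generated by $\chi_Pf$ obeys the same bound.

Let $y$ be the sum of the $y_{P,\theta}$ over those pairs for which the bound on
$S_{P,\theta}$ is smaller than the bound on $j_{P,\theta}$. Put $w=u_\la-y$. Since
$u(0)\in H^1$, we have $\|w(0)\|_{L^2}\ls\la^{-1}$. Duhamel's formula and
\eqref{str} give, for $2\le p\le\infty$,
\begin{equation}\label{w}
\|w\|_{L^\infty_tL^2_x}+\la^{-1+2/p-\ve}\|w\|_{L^2_tL^p_x}\ls\la^{-1}+\Sigma_q,
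\end{equation}
where
\[
\Sigma_q=\sum_P\sum_{\theta\gtrsim1/P}P^\ve
\min\big\{(\la\theta)^{-1}P^{8/q-2},\ \theta^2P^{-1}\big\}.
\]
As $m_P\ls P^{-5+\ve}$, the bounds \eqref{y} are summable in $P$ and $\theta$ for
$r<\frac52$. By Bernstein's inequality, the functions $y$ and $E^\parallel_\la$ are
then summable over $\la$ in $L^\infty_tL^p_x$, for all $2\le p<15$.

First take $q$ close to $4$, as \eqref{q4} allows. Up to a factor $P^\ve$, the
minimum in $\Sigma_q$ is at most $P/\la$. By the geometric mean with weights
$\frac23$ and $\frac13$, it is also at most $\la^{-2/3}P^{-1/3}$. Hence
$\Sigma_q\ls\la^{-3/4+\ve}$, and \eqref{w} gives $K\in L^2(J;L^p)$ for $2\le p<8$.

Next take $q$ close to $8$. The minimum is now $\ls P^\ve\min\{\la^{-1},P^{-1}\}$, so
$\Sigma_q\ls\la^{-1+\ve}$. By \eqref{w}, and \eqref{y} with $r=2$,
\[
\|K_\la\|_{L^\infty(J;L^2)}\ls\la^{-1+\ve},
\]
which is the asserted regularity of the field. Moreover, the functions $w$ are
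summable over $\la$ in $L^2_tL^p_x$ for every finite $p\ge2$. Thus
$K\in L^2(J;L^p)$ for $2\le p<15$, and Lemma \ref{lem_Lp} proves \eqref{moment} when
$k<12$.

If $k\ge12$, the same lemma gives $m_P\ls P^{-11}$. The bounds \eqref{y} are then
summable for $r=3$, and so $K\in L^2(J;L^p)$ for every finite $p\ge2$. A last
application of Lemma \ref{lem_Lp} gives \eqref{moment}, and Theorem \ref{thm2} is
proved.\qed

\end{document}
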